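\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{ndefn}{Definition}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\wt}{\widetilde}
\newcommand{\piq}{\pi^{\Q}}
\newcommand{\fg}{\mathfrak g}
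\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fG}{\mathfrak G}
\newcommand{\sG}{\mathsf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\Man}{\mathbf{Man}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Graph Complexes and Moduli Spaces of Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $3\le p\le q-2$ the stable rational cohomology of the diffeomorphism groups of $\#^gS^p\times S^q$ is generated by Miller--Morita--Mumford and Borel classes precisely when $q<2p$, and we compute it in that case. For $q\ge 2p$ it grows superexponentially, with new classes coming from a truncated Lie graph complex. The key step is a stable comparison of diffeomorphisms and block diffeomorphisms that is valid in all degrees.
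\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History and Motivation}
There are two established routes to the cohomology of diffeomorphism groups in high dimensions. One computes block diffeomorphisms by surgery and corrects the result by pseudoisotopy theory, which works in a range of degrees bounded by the dimension. The other began with Madsen and Weiss' solution of the Mumford conjecture \cite{MW}. It has no such bound, but requires the manifold to be stabilized by connected sums. Its basic examples are
\[U^{p,q}_{g,1}=\#^g(S^p\times S^q)\setminus\mathrm{Int}\,D^d,\qquad p\le q,\quad d=p+q.\]
Let $\theta^m\colon BO(d)\langle m\rangle\to BO(d)$ be the $m$-connected cover and $\MT\theta^m$ its Madsen--Tillmann spectrum. The Pontryagin--Thom construction gives the \emph{scanning map}
\[\mathbf B^{p,q}_\infty=\colim_{g\to\infty}\BDiff_\partial(U^{p,q}_{g,1})\longrightarrow\Omega^\infty_0\MT\theta^p,\]
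whose image in rational cohomology is generated by the Miller--Morita--Mumford classes $\kappa_c$. For $p<q$ the action on $H_p$ also provides the \emph{Borel classes}, pulled back from $BGL_\infty(\Z)$, in degrees $5,9,13,\dots$. The literature falls into three cases.
\begin{enumerate}
\item[i)] For $p=q$ the scanning map is a homology equivalence, by \cite{MW} and the work of Galatius and Randal-Williams \cite{GRW14,GRW17}.
\item[ii)] For $q=p+1$ it is not, by Ebert's vanishing theorem \cite{E}. Hebestreit and Perlmutter \cite{HP} showed that a further stabilization nevertheless has the homology of an infinite loop space, and asked whether it carries classes that do not come from the Madsen--Tillmann spectrum. Ebert and Reinhold \cite{ER} found none on $\mathbf B^{p,p+1}_\infty$ up to degree $p-3$.
\item[iii)] For $q\ge p+2$, Perlmutter \cite{P} proved homological stability when $q<2p-2$, and Stoll \cite{St} computed the stable cohomology of the homotopy automorphisms when $q\le 2p-2$. We know of no computation for diffeomorphisms outside the pseudoisotopy range.
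\end{enumerate}
The present paper treats the third case, in even and odd dimensions. It shows that classes of the kind asked for in \cite{HP} do exist there, and says exactly when.

\begin{mthm}
Let $3\le p\le q-2$. Then $H^*(\mathbf B^{p,q}_\infty;\Q)$ is generated by Miller--Morita--Mumford classes and Borel classes if and only if $q<2p$.
\end{mthm}

Both implications are made quantitative in Section \ref{statement}. Before that we explain the method.

\subsection{The middle dimensional case}
Parametrized surgery works when middle dimensional summands are available without limit. In dimension $2n$ the results of \cite{GRW17} then describe the moduli space of an arbitrary manifold stabilized by $S^n\times S^n$. In dimension $2n+1$, Lobo Fernandes \cite{LF}, extending Botvinnik and Perlmutter \cite{BP}, proved an analogue for stabilization by $S^n\times D^{n+1}$ with part of the boundary left free. Combining the two with the Lagrangian subspaces of \cite{HP}, we shall be able to handle the manifolds
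\[W_{g,h}=U^{p,q}_{g,1}\,\natural\,U^{n,k}_{h,1},\qquad n=\lfloor d/2\rfloor,\quad k=\lceil d/2\rceil,\]
as both $g$ and $h$ go to infinity. The problem is to return to $h=0$.

\subsection{The general case}
We do this by proving that, after group completion, adding the middle dimensional summands has rationally \emph{the same effect on diffeomorphisms as on block diffeomorphisms} (Theorem \ref{comparison}). This does not require knowing the homology of $\wt{\Diff}_\partial(W)/\Diff_\partial(W)$. We only use that, by multiple disjunction, its chains are built naturally from tensor powers of the chains of $W$.

The effect on block diffeomorphisms can be computed. Their Lie model is the non-negative part of a Lie algebra of trees, and without this truncation the effect would come from arithmetic groups alone. The truncation contributes exactly those graphs all of whose vertices have been discarded. A trivalent vertex is discarded as soon as $q\ge2p$.

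\subsection{Statement of results}\label{statement}
Let $3\le p\le q-2$ and $p\le m\le q$. Let $r$ be the largest integer with $r(p-1)<d-2$, so that $r\ge3$ if and only if $q\ge2p$.

\begin{ndefn}
The rational chain complex $\fG^{p,q}_m$ is spanned by finite connected graphs in which each vertex is
\begin{enumerate}
\item[(i)] of valence $3\le s\le r$ and decorated by an element of the cyclic Lie operad $\Lie((s))$, or
\item[(ii)] a \emph{hair}: univalent and decorated by a Pontryagin class $p_i$ with $m<4i\le q$.
\end{enumerate}
A graph with $e$ edges and $v$ vertices of type (i) has degree $(d-1)e-(d-2)v+\sum_{\mathrm{hairs}}(4i-d)$. The differential contracts edges between distinct vertices of type (i) and discards terms of valence above $r$. Signs are fixed in Section \ref{truncated}.
\end{ndefn}

Let $\cM$ be the monoid formed by the moduli spaces of the $U^{p,q}_{g,1}$ with their standard $\theta^m$-structures, and put $\cM^+=\Omega_0B\cM$. For $m=p$ this space has the homology of $\mathbf B^{p,q}_\infty$. Put $K=BGL_\infty(\Z)^+$. Scanning and the action on $H_p$ give a map
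\[\cM^+\longrightarrow Y=\begin{cases}\Omega^\infty_0\MT\theta^m\times K& d\text{ even},\\ \Omega^\infty_0\MT\theta^m&d\text{ odd}.\end{cases}\]
Write $\piq_j$ for rational homotopy groups and $\Lambda_j=L_{d+j}(\Z)\otimes\Q$, which is $\Q$ if $4\mid d+j$ and zero otherwise.

\begin{thmA}
If $m\ge d/2$, then $\piq_j(Y,\cM^+)\cong\Lambda_j\oplus H_{j-1}(\fG^{p,q}_m)$ for all $j\ge1$.
\end{thmA}

For example, if $2p\le q\le3p-2$ the differential vanishes, and the second summand is the space of unitrivalent graphs with no IHX relation imposed. The next two results involve no tangential structure and together give the Main Theorem.

\begin{thmB}
If $q<2p$, then $H^*(\mathbf B^{p,q}_\infty;\Q)$ is the free graded commutative algebra on
\begin{enumerate}
\item[(a)] the classes $\kappa_c$, for $c$ in a basis of $H^{>d}(BO(d)\langle p\rangle;\Q)$ modulo the linear span of the Hirzebruch classes $L_s$ and the products $p_ip_l$ with $4i,4l\le q$, and
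\item[(b)] the Borel classes, if $d$ is even.
\end{enumerate}
\end{thmB}

\begin{thmC}
If $q\ge2p$, there is a $c>0$ with $\dim H_j(\mathbf B^{p,q}_\infty;\Q)\ge j^{cj}$ for infinitely many $j$.
\end{thmC}

\subsection{Remarks}
All results are rational and concern the colimit over $g$; we prove no homological stability. For $q\ge2p$ we obtain the exact formula of Theorem A only for $m\ge d/2$, and we do not determine the map $\piq_j(Y)\to H_{j-1}(\fG^{p,q}_m)$, whose source grows polynomially in $j$. The assumption $p\ge3$ comes from multiple disjunction.

The passage from Lie algebras to graphs is due to Kontsevich \cite{Ko}, and was brought to block diffeomorphisms by Berglund and Madsen \cite{BM}. The cancellation of bivalent vertices in Section \ref{graphs} extends an idea of Stoll \cite{St}, in whose range no trivalent vertex is discarded. Reaching odd dimensions through handlebodies follows Krannich and Randal-Williams \cite{KRW}, and Section \ref{discs} is modelled on the resolutions of \cite{GRW17}.

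\subsection{Organization of the paper}
Section \ref{setup} introduces the moduli spaces, states three technical theorems and deduces the results above. Sections \ref{block}, \ref{compare} and \ref{middle} prove these theorems in turn. Section \ref{discs} supplies a geometric statement needed in odd dimensions.

\section{Moduli Spaces of Products of Spheres}\label{setup}

\subsection{Some monoids of manifolds}
We keep the notation above, so $p<n\le k<q$ and $d\ge8$. Chains and homology are rational, and limits, colimits and tensor products are derived. A complex is \emph{$c$-connective} if its homology vanishes below degree $c$.

Our manifolds are domains or hypersurfaces in Euclidean space, and so have standard stable framings and $\theta^m$-structures. Let $\cM(W)$ be the component of $W$ in the moduli space of $\theta^m$-manifolds with boundary $\partial W$. If $\partial W$ is a sphere, it makes no difference whether structures are fixed on $\partial W$ or at one of its points, as $m\le d-3$. The stable tangent bundle of a block bundle gives a map
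\begin{equation}\label{derivative}
B\wt{\Diff}_\partial(W)\longrightarrow\Map_*(W,BO)\sslash\hAut_\partial(W),
\end{equation}
and we let $\wt\cM(W)$ be the standard component of its pullback along $BO\langle m\rangle\to BO$. The fibre of $\cM(W)\to\wt\cM(W)$ is $\Phi(W)=\wt{\Diff}_\partial(W)/\Diff_\partial(W)$, which is simply connected by Cerf's theorem. Boundary connected sum makes
\[\cM=\coprod_g\cM(W_{g,0})\ \subset\ \cN=\coprod_{g,h}\cM(W_{g,h})\]
into homotopy commutative monoids.

For odd $d$ we need three more. Put $m'=\max(m,k)$ and $V_j=\natural^jS^n\times D^{n+1}$. Let $\cS_j$ be the moduli space of $U^{n,n}_{j,1}$ with $\theta^{m'}$-structure. Let $\cT_{g,h,j}$ be the moduli space of $W_{g,h}\natural V_j$ with only a disc in the boundary fixed, and with a $\theta^m$-structure that is lifted to $\theta^{m'}$ on the boundary. Restriction to the boundary maps $\cT_{g,h,j}$ to $\cS_j$. Let $\cL_j\to\cS_j$ be the covering through which $\colim_{g,h}\cT_{g,h,j}\to\cS_j$ factors with connected fibres. Taking disjoint unions gives monoids
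\[\cN\longrightarrow\cT\longrightarrow\cL\longrightarrow\cS.\]
Over $\cL_j$ the Lagrangian $L=\ker(H_n(\partial V_j)\to H_n(V_j))$ is preserved.

The block versions are denoted $\wt\cM,\wt\cN,\wt\cS,\wt\cL$, and for any of these monoids $(-)^+$ means $\Omega_0B(-)$. By the group completion theorem its homology is the stable homology, which is free graded commutative on its rational homotopy. Let $GW$ be the plus construction of the stable isometry group of the hyperbolic $(-1)^n$-symmetric form over $\Z$. By Borel \cite{B74}, $\piq_jGW$ is $\Q$ for $4\mid 2n+j$ and zero otherwise.

\subsection{The technical theorems}
Call $p_ip_l$ \emph{small} if $m<4i\le4l\le q$. It is \emph{of the first kind} if moreover $4i>n$ and $4l>k$, and \emph{of the second kind} otherwise. The second kind does not occur for $m\ge k$.

\begin{theorem}\label{blockthm}
The action on $H_n$ maps $\piq_j(\wt\cN^+,\wt\cM^+)$ onto $\piq_jGW$ for even $d$, and onto $\piq_jK$ for odd $d$. Let $R_j$ be the kernel.
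\begin{enumerate}
\item[(i)] If $m\ge k$, then $R_j\cong H_{j-1}(\fG^{p,q}_m)$.
\item[(ii)] If $q<2p$, then $\dim R_j$ is at most the number of monomials of the first kind of degree $d+j$.
\item[(iii)] If $q\ge2p$, the kernel of $\piq_j\wt\cM^+\to\piq_j\wt\cN^+$ has dimension at least $j^{cj}$, for some $c>0$ and infinitely many $j$.
\item[(iv)] For odd $d$ the action on $H_n$ induces $\piq_*(\wt\cS^+,\wt\cL^+)\cong\piq_*(GW,K)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{comparison}
The maps $\piq_*(\cN^+,\cM^+)\to\piq_*(\wt\cN^+,\wt\cM^+)$ and $\piq_*(\cS^+,\cL^+)\to\piq_*(\wt\cS^+,\wt\cL^+)$ are isomorphisms.
\end{theorem}

Map $\cN^+$ to $Y'=\Omega^\infty_0\MT\theta^m\times K$ by scanning together with the action on $H_p$ for even $d$, and on $H_n$ for odd $d$. Let $Q_j$ have as basis the monomials of the second kind of degree $d+j$.

\begin{theorem}\label{reference}
Suppose that $m\ge k$, or that $m=p$ and $q<2p$. Let $j\ge1$. For even $d$ we have $\piq_j(Y',\cN^+)\cong Q_j$. For odd $d$ there is an exact sequence
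\[Q_{j+1}\longrightarrow\Lambda_j\longrightarrow\piq_j(Y',\cN^+)\longrightarrow Q_j.\]
\end{theorem}

\subsection{Deduction of the main results}
We use two vanishing results. For $4s>d$ the class $\kappa_{L_s}$ vanishes on $\cM^+$, and for odd $d$ also on $\cN^+$. For odd $d$ this is \cite{E}, and for even $d$ it is the family signature theorem \cite{A}, since $H_n(W_{g,0})=0$. Secondly, $\kappa_{p_ip_l}$ vanishes on $\cM^+$ when $p_ip_l$ is small. Indeed $p_i$ is trivial on the fibres and has degree at most $q$, so it has Serre filtration at least $4i-p$. The product then has filtration at least $4i+4l-2p>4i+4l-d$.

For $4s>d$ the class $L_s\in H^*(BO(d)\langle m\rangle)$ is not in the span of the small monomials. For $s\le n$ this is because it involves $p_s$. For $s>n$ there are no small monomials of degree $4s$, while $s$ is a sum of integers in $(m/4,n]$ and all coefficients of $L_s$ are non-zero \cite{BB}.

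The map from $\cM^+\to Y$ to $\cN^+\to Y'$ gives, by Theorems \ref{blockthm} and \ref{comparison}, a long exact sequence
\begin{equation}\label{les}
\cdots\longrightarrow R_j'\longrightarrow\piq_j(Y,\cM^+)\longrightarrow\piq_j(Y',\cN^+)\longrightarrow R'_{j-1}\longrightarrow\cdots
\end{equation}
with $R'_j\cong R_j\oplus\Lambda_j$ for even $d$ and $R_j'=R_j$ for odd $d$.

\begin{proof}[Proof of Theorem A]
For even $d$ the third term of (\ref{les}) vanishes. For odd $d$ it is $\Lambda_j$, and $\piq_jY$ maps onto it, because $\kappa_{L_s}$ is non-zero on $\piq_{4s-d}Y$ and zero on $\piq_{4s-d}\cN^+$. So (\ref{les}) breaks into short exact sequences. Now apply Theorem \ref{blockthm} (i).
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $m=p$. Let $N_j$ be $\dim\Lambda_j$ plus the number of small monomials of degree $d+j$. By (\ref{les}) and Theorems \ref{blockthm} (ii) and \ref{reference} we have $\dim\piq_j(Y,\cM^+)\le N_j$. By the vanishing results the cokernel of $\piq_j\cM^+\to\piq_jY$ has dimension at least $N_j$. Hence $\piq_jY\to\piq_j(Y,\cM^+)$ is onto for all $j$. So $\piq_*\cM^+$ injects into $\piq_*Y$, with image the common kernel of the vanishing classes.
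\end{proof}

\begin{proof}[Proof of Theorem C and the Main Theorem]
Take $m=p$. The kernel in Theorem \ref{blockthm} (iii) is the image of $\piq_{j+1}(\wt\cN^+,\wt\cM^+)$. By Theorem \ref{comparison} it therefore lies in the image of $\piq_j\cM^+$, which proves Theorem C. The algebra generated by the $\kappa_c$ and the Borel classes grows at most exponentially, so Theorems B and C imply the Main Theorem.
\end{proof}

\section{Block Diffeomorphisms and Graph Complexes}\label{block}

\subsection{Lie models}
Let $W=W_{g,h}$, which is a wedge of spheres. Put $H=\wt H_*(W)$, and let $G$ be the reductive group of graded isometries of $H$. The boundary sphere defines an element $\omega$ of the free graded Lie algebra $\mathbb L$ on $s^{-1}H$. The derivations annihilating $\omega$ form the Lie algebra \cite{Ko,BM}
\[\fd=\bigoplus_{v\ge2}\fd^v,\qquad\fd^v=s^{2-d}\big(\Lie((v))\otimes(s^{-1}H)^{\otimes v}\big)_{\Sigma_v}.\]
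Its bracket pairs two factors of $H$ and composes in the operad. It acts on $H$ through $\fd^2$. Let $\fn\subset\fd^2$ be the part of positive degree, and put
\[\ff=(\fn\oplus\fd^{\ge3})\ltimes\bigoplus_{4i>m}s^{4i-d-1}H,\qquad\fg=\ff_{\ge0},\]
where the last factor is abelian. We write $C_*$ also for Chevalley--Eilenberg chains.

\begin{proposition}\label{model}
Let $\Gamma\subset G$ be the image of $\pi_1\wt\cM(W)$. In the colimit over $g$, or over $g$ and $h$, there are isomorphisms
\[H_*\big(\wt\cM(W);\wt C_*(W)^{\otimes l}\big)\cong H_*(G(\Z))\otimes H_*\big(C_*(\fg;H^{\otimes l})_G\big),\qquad l\ge0.\]
They are compatible with the coalgebra and comodule structures and with $\wt\cM\subset\wt\cN$. The same holds for $\wt\cS$.
\end{proposition}

\begin{proof}
By surgery theory the fibre of (\ref{derivative}) has finitely many components and finite homotopy groups, see \cite[Theorem 1.1]{BM} and \cite[Section 3]{ER}. So $\wt\cM(W)$ is rationally acyclic over a finite cover of $\Map_*(W,BO\langle m\rangle)_0\sslash\hAut_\partial(W)$.

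Equivariant Lie models for spaces of this kind are constructed in \cite{BZ,St}, and here they amount to the following. Evaluation at $\omega$ maps the derivations of positive degree onto $\mathbb L_{>d-2}$. Hence $\hAut_\partial(W)$ has rational homotopy groups $\fd_{>0}$, and by the Sullivan--Wilkerson theorem its group of components maps with finite kernel onto an arithmetic subgroup of $\mathrm{Aut}(\mathbb L,\omega)=G\ltimes\exp(\fd^{\ge3}_0)$. Write $|-|$ for the realization of nilpotent Lie algebras. It follows that $|\fg\ltimes\mathbb L|\sslash G(\Q)\to|\fg|\sslash G(\Q)$ is the universal fibration with fibre $W_\Q$, trivialized boundary, and a fibrewise nullhomotopic pointed map to $BO\langle m\rangle_\Q$. It follows too that $\Gamma$ is arithmetic, and that the classifying map $\wt\cM(W)\to|\fg|\sslash\Gamma$ is a homology isomorphism on fibres over $B\Gamma$, also for the fibre powers of the universal fibration. Boundary connected sum corresponds to the free product of Lie algebras and the sum of the elements $\omega$, so all this is compatible with enlarging $W$.

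As $C_*(\mathbb L)\to\Q\oplus H$ is an equivariant quasi-isomorphism, the left hand side is the hyperhomology of $\Gamma$ with coefficients in $C_*(\fg;H^{\otimes l})$. In each degree this is an algebraic representation of bounded tensor degree. By Borel \cite{B74,B81}, in a range growing with the ranks, its non-trivial irreducible summands have no homology and $H_*(\Gamma)\cong H_*(G(\Z))$.
\end{proof}

\subsection{Cancelling bivalent vertices}\label{graphs}
Let $I$ be the set of degrees of $H$. It is $\{p,q\}$ for $\wt\cM$ and $\{p,n,k,q\}$ for $\wt\cN$. By invariant theory $(H^{\otimes N})_G$ has, stably, a basis of perfect matchings of the $N$ factors together with a \emph{label} in $I$ for each factor, such that matched labels add up to $d$. So $\colim C_*(\ff;H^{\otimes l})_G$ is spanned by graphs with labelled half-edges and $l$ numbered legs. Their vertices are \emph{Lie vertices} of valence at least $3$, \emph{hairs} decorated by some $p_i$ with $4i>m$, and bivalent vertices whose labels add up to more than $d$. The differential contracts one edge, which either joins two distinct Lie vertices or is adjacent to a bivalent vertex.

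The subcomplex given by $\fg$ consists of the graphs without \emph{negative} vertices. Here a Lie vertex is negative if its labels satisfy $\sum(a-1)<d-2$, and a hair if its label satisfies $a\le d-4i$. Since $p\ge3$:
\begin{equation}\label{negative}
\parbox{0.85\textwidth}{A negative vertex has no label $q$. A negative Lie vertex has at most one label other than $p$. If $m\ge k$, a negative hair has label $p$.}
\end{equation}

Erasing the labels and bivalent vertices of a graph leaves its \emph{core} $\gamma$. The labels met on entering the successive segments of an edge of $\gamma$ form a chain $a_0<\dots<a_t$ in $I$. In particular there are no circles of bivalent vertices. The two ends of the edge carry the labels $a_0$ and $d-a_t$, and contracting a segment deletes one $a_i$. So the graphs with core $\gamma$ correspond to the cells of $(\Delta^I)^{E(\gamma)}$, and passing to a face can only raise the labels at the ends. Thus the cells without negative vertices form a subcomplex $X_\gamma$.

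Filter by the number of Lie vertices. The associated graded is a sum over cores of the cellular chains $C_*(X_\gamma)$, tensored with the decorations of $\gamma$, shifted, and divided by $\mathrm{Aut}(\gamma)$. For $\ff$ the same holds with the whole product of simplices in place of $X_\gamma$.

For a set $S$ of vertices of $\gamma$, legs not being counted as vertices, let $Z_S$ be the quotient complex of $C_*((\Delta^I)^{E(\gamma)})$ spanned by the cells in which all of $S$ is negative.

\begin{lemma}\label{acyclic}
Let $\gamma$ be connected and $S\neq\emptyset$. Then $Z_S$ has no homology if
\begin{enumerate}
\item[(i)] some edge has exactly one end in $S$, or
\item[(ii)] $I=\{p,n,k,q\}$, and $m\ge k$ or $\gamma$ has no hairs.
\end{enumerate}
If $Z_S$ has no homology for all $S\ne\emptyset$, then $X_\gamma$ has the homology of a point.
\end{lemma}

\begin{proof}
Filter $Z_S$ by the labels at the vertices of $S$. Each graded piece is a tensor product over the edges. An edge with just one end in $S$, of label $a$, contributes the chains in $I$ with minimum $a$. This is the augmented complex of the simplex on $\{b\in I\mid b>a\}$, which is non-empty by (\ref{negative}). That proves (i).

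For (ii) we may now assume that there are no legs and that $S$ contains all vertices. An edge with label $p$ at both ends contributes the augmented complex of the simplex on $\{n,k\}$. So in a graded piece with homology, every edge has an end with another label. By (\ref{negative}) there are then at most as many edges as Lie vertices. This is impossible, since Lie vertices are at least trivalent and $\gamma$ has an edge.

The last claim follows from the inclusion--exclusion resolution
\[0\to C_*(X_\gamma)\to Z_\emptyset\to\bigoplus_{|S|=1}Z_S\to\bigoplus_{|S|=2}Z_S\to\cdots.\qedhere\]
\end{proof}

\begin{lemma}\label{lagrangian}
Proposition \ref{model} holds for $\wt\cL$, with first factor $H_*(GL_\infty(\Z))$ and the same second factor as for $\wt\cS$, compatibly with $\wt\cL\to\wt\cS$.
\end{lemma}

\begin{proof}
For $\wt\cS_j$ we have $\fg_0=0$, so its fundamental group acts on $H$ with finite kernel. The image $P$ of $\pi_1\wt\cL_j$ has finite index in the integral stabilizer of $L$. Indeed, every automorphism of $H_n(V_j;\Z)$ is induced by an embedding $V_j\to V_j$ preserving the tangential structure, and finger moves change the linking matrix of the cores by any $x+(-1)^{n+1}x^t$. These embeddings are isotopic to diffeomorphisms by the $h$-cobordism theorem.

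It thus suffices to see that $H_*(P;H^{\otimes N})\to H_*(GL_j(\Z))\otimes(H^{\otimes N})_G$ is stably an isomorphism. Let $\mathfrak u$ be the abelian nilradical of the stabilizer of $L$. By Nomizu's and Borel's theorems the source is $H_*(GL_j(\Z))\otimes H_*(\mathfrak u;H^{\otimes N})_{GL_j}$. The second factor is computed by graphs as above, with only legs and bivalent vertices, and with the two labels $H/L<L$. This gives one cube for each matching of the legs, as required.
\end{proof}

\begin{corollary}\label{free}
For $F=\wt C_*(-)^{\otimes l}$, the stable homology of $\wt\cM$ with coefficients in $F$ is a free module over $H_*(\wt\cM^+)$, on a basis which maps to a basis of the corresponding module for $\wt\cN$. The same holds for $\wt\cL\to\wt\cS$.
\end{corollary}

\begin{proof}
These are Hopf modules, so they are free on their coaction invariants. Each graph complex is the tensor product of the graphs without legs and the graphs with a leg in every component. The invariants are therefore the homology of the latter. For their cores $X_\gamma$ has the homology of a point, for both choices of $I$, by Lemma \ref{acyclic} (i). So $\wt\cM\to\wt\cN$ induces an isomorphism on invariants. For $\wt\cL\to\wt\cS$ use Lemma \ref{lagrangian}.
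\end{proof}

Let $\sG(-)$ denote the complex of connected graphs without legs. From now on $\fg,\ff$ refer to $\wt\cM$ and $\fg',\ff'$ to $\wt\cN$. Taking primitives in Proposition \ref{model} gives the first sentence of Theorem \ref{blockthm}, with
\[R_j\cong H_j(\sG(\fg'),\sG(\fg)).\]
Taking primitives in Lemma \ref{lagrangian} gives part (iv).

\begin{proof}[Proof of Theorem \ref{blockthm} (ii)]
For $q<2p$ no Lie vertex is negative. By Lemma \ref{acyclic} (i) the only cores that can contribute to $R_*$ are single edges between hairs $p_i,p_l$, say with $i\le l$. There $X_\gamma$ is the simplex on $\{a\in I\mid d-4i<a<4l\}$, with its vertices in degree $4i+4l-d$. It is empty for $\fg$ and non-empty for $\fg'$ precisely when $p_ip_l$ is of the first kind.
\end{proof}

\subsection{The truncated graph complex}\label{truncated}
By (\ref{negative}) all labels in $\ff_{<0}$ are $p$, so $\ff_{<0}$ is an abelian subalgebra complementary to the subalgebra $\fg$. Let $\Pi$ be the projection onto it. For any such splitting, Voronov \cite{V} shows that $\hat\fg=\ff\oplus s^{-1}\ff_{<0}$ is an $L_\infty$-algebra whose only operations are the bracket of $\ff$ and
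\[\{y,a_1,\dots,a_t\}=\Pi[\dots[y,a_1],\dots,a_t],\qquad y\in\ff,\quad a_i\in\ff_{<0},\quad t\ge0.\]
The inclusion $\fg\to\hat\fg$ is a strict quasi-isomorphism and the projection $\hat\fg\to\ff$ is strict.

Call the vertices from $s^{-1}\ff_{<0}$ \emph{white}. Let $\fG\subset\sG(\hat\fg)$ be spanned by the graphs whose core has only white vertices. Each edge of such a core contains exactly one bivalent vertex $x$. The only operation acting non-trivially on these graphs is $\{x,a,b\}$, which contracts that edge if $a,b$ are Lie vertices and the resulting valence is at most $r$. A white vertex of valence $s$ has degree $s(p-1)-d+2$, a white hair has degree $4i-q-1$, and $x$ has degree $q-p+1$. Adding these up shows that $\fG$ is the complex $\fG^{p,q}_m$ of the introduction, and this fixes the signs there.

\begin{proposition}\label{fibre}
There is a fibre sequence $\fG\to\sG(\fg)\to\sG(\ff)$, compatible with the gradings by loop order and number of hairs.
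\end{proposition}

\begin{proof}
Filter the kernel of $\sG(\hat\fg)\to\sG(\ff)$ by the number of vertices of the core, and then by the number of these that are not white. The graded pieces are given by the complexes $Z_S$, where $S\neq\emptyset$ is the set of white vertices. By Lemma \ref{acyclic} (i) those outside $\fG$ have no homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blockthm} (i)]
The map $\sG(\ff)\to\sG(\ff')$ is a quasi-isomorphism, since simplices are contractible. For $m\ge k$ so is $\sG(\fg')\to\sG(\ff')$, by Lemma \ref{acyclic} (ii). Now apply Proposition \ref{fibre}.
\end{proof}

\subsection{Proof of Theorem \ref{blockthm} (iii)}
Consider only graphs without hairs. For these the last argument applies for every $m$, so it suffices to bound the rank of $H_*(\fG)\to H_*(\sG(\hat\fg))$ from below. Call a graph \emph{rigid} if it is simple, connected, triangle-free and has no automorphisms. For fixed $\Delta\ge3$ and large even $t$ there are at least $\varepsilon^tt^{t/2}$ rigid $\Delta$-regular graphs with $t$ vertices, for some $\varepsilon>0$ \cite{Bo}. We shall produce independent classes indexed by them, in a degree linear in $t$.

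If $r=3$ the differential of $\fG$ vanishes, and rigid trivalent graphs of loop order $\ell$ are independent in degree $(\ell-1)(d+1)$. The homology of $\sG(\ff)$ is carried by $0$-cells. With $v\le2\ell-2$ Lie vertices these have degree $(\ell-1)(d-2)+v\le(\ell-1)d$. So the classes survive by Proposition \ref{fibre}.

Let $r\ge4$, and let $\fb\subset\fg$ be the part of $\fd^{r+1}$ with all labels $p$. A bracket with a component in $\fb$ must involve a negative vertex, so $[\fg,\fg]$ has no such component. Voronov's construction therefore also applies to $\ff_{<0}\oplus\fb$. Counting valences and labels, the result is a central extension of $\hat\fg$ by $s^{-1}\fb$. Its cocycle and the projection to $\fn$ form an $L_\infty$-map from $\hat\fg$ to the abelian Lie algebra $\fn\oplus\fb$. This gives a chain map
\[\mu\colon\sG(\hat\fg)\longrightarrow\sG(\fn\oplus\fb)\]
whose target is spanned by decorated $(r+1)$-regular graphs and has zero differential. On $\fG$ the map $\mu$ is the signed sum of the contractions of those perfect matchings that produce $(r+1)$-regular graphs.

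Take the incidence graph of the Fano plane. Leave its seven lines trivalent, and give each of its seven points $r-3$ free half-edges. Decorate all vertices by non-zero elements. Insert a copy of this piece into every vertex of a rigid $7(r-3)$-regular graph $\lambda$. The result $z_\lambda\in\fG$ is a cycle, as every edge contraction exceeds valence $r$.

A matching contributing to $\mu(z_\lambda)$ pairs each line with one of its points, and such matchings exist. Contraction joins that point to the other two points of the line, and leaves non-zero decorations. Each piece becomes a simple $4$-regular graph on its seven points, and this graph determines the matching. Every edge of such a graph lies in a triangle, while no edge coming from $\lambda$ does. So each term of $\mu(z_\lambda)$ determines $\lambda$. An isomorphism between two terms is the identity on $\lambda$, hence on all points, hence on all edges. The terms thus have no automorphisms and do not cancel, and the $\mu(z_\lambda)$ are linearly independent.\qed

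\section{Comparing Diffeomorphisms and Block Diffeomorphisms}\label{compare}

\subsection{Admissible functors}
Fix a dimension $d\ge8$. Let $\Man$ be the $\infty$-category of manifolds built from $D^d$ by attaching handles of index between $3$ and $d-3$ away from a disc in the boundary. Its morphisms are the embeddings fixing that disc. Let $\Man_3$ be the full subcategory on the manifolds $\natural^aS^3\times D^{d-3}$, which are those with only $3$-handles. Write $A=H_3(-;\Z)$. By general position and immersion theory, the morphisms in the homotopy category of $\Man_3$ are the pairs
\[(f,\phi)\in\Hom(A,A')\times\Hom(A,\pi_3SO).\]
Those with $\phi=0$ form the category $\mathcal F$ of finitely generated free abelian groups.

A \emph{handle $t$-cube} is a diagram $S\mapsto M_S$, $S\subset\{1,\dots,t\}$, obtained by attaching $t$ disjoint handles to $M_\emptyset$.

\begin{defn}
A functor $F$ from $\Man$ to chain complexes is \emph{convergent} if, for all $t\ge0$, its total cofibre on every handle $t$-cube with handles of index at least $4$ is $t$-connective. It is \emph{admissible} if in addition each $H_iF$ is a polynomial functor on $\mathcal F$.
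\end{defn}

Convergent functors are closed under colimits, and admissible ones under cofibres. Both are closed under tensor products. To see this, filter a cube by the free cubes on the total cofibres of its faces $[\emptyset,S]$, and note that a tensor product of free cubes at $S$ and $S'$ is free at $S\cup S'$. The functor $\bar C=s^{-3}\wt C_*$ is clearly admissible. Extension by the identity makes $\Phi$ a functor from $\Man$ to pointed connected spaces.

\begin{lemma}\label{phi}
The functor $C_*\Phi$ is admissible.
\end{lemma}

\begin{proof}
We claim that, in any dimension and for $t\ge1$, $\Phi$ takes handle $t$-cubes with handles of index at least $3$ to $1$-cartesian cubes. Write $\mathcal C$ for the concordance group. The total fibre of $B\mathcal C(M_\bullet)$ is that of the $(t-1)$-cube of concordance embeddings of the last cocore. Goodwillie's multiple disjunction lemma (\cite{G90}, see also \cite{GK}) says that this cube is $\sum(j_i-2)$-cartesian, where the $j_i\ge3$ are the indices of the $t$ handles. For $t=1$ one has Hudson's theorem instead. In particular the total fibre is connected.

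Now use the natural fibre sequence $\Phi(M\times I)\to B\mathcal C(M)\to\Phi(M)$. By induction on $t$, the limits of the punctured cubes for $\Phi(M_\bullet\times I)$ and $\Phi(M_\bullet)$ are connected. The total fibre of $B\mathcal C(M_\bullet)$ therefore hits all components of that of $\Phi(M_\bullet)$, which proves the claim.

By the dual Blakers--Massey theorem \cite[Theorem 2.6]{G92} the total cofibre of $C_*\Phi(M_\bullet)$ is then $t$-connective. This gives convergence. Applied to cubes of $3$-handles, it shows that $H_i\Phi$ has degree at most $i$ on $\mathcal F$.
\end{proof}

\begin{proposition}\label{calculus}
Let $\delta$ assign chain complexes to functors on $\Man$, functorially and preserving colimits and connectivity. Suppose that $\delta(\bar C^{\otimes l})$ is $c$-connective for all $l\ge0$. If $F$ is admissible with $e$-connective values, then $\delta(F)$ is $(c+e)$-connective.
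\end{proposition}

\begin{proof}
\emph{Step 1: A map of convergent functors which is an equivalence on $\Man_3$ is an equivalence.} Induct on the top index $j\ge4$ of a handle of $M$, and on the number of such handles. Removing subsets of $t$ parallel cocores of one of them gives a handle $t$-cube ending in $M$. In all other entries the handle is replaced by handles of index $j-1$, so there the map is an equivalence. Its cofibre at $M$ is thus $t$-connective, for every $t$.

\emph{Step 2: Convergent functors are left Kan extended from $\Man_3$.} For $T\in\Man_3$ the functor $C_*\Emb(T,-)$ is convergent. Indeed, its total cofibre on a cube ending in $M$ consists of the chains of $\Emb(T,M)$ relative to the open set where the $3$-dimensional spine of $T$ misses at least one of the $t$ cocores. Meeting all of them is a condition of codimension at least $t$. The Kan extension of any connective functor is a colimit of such functors, so it is convergent, and Step 1 applies.

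\emph{Step 3: Reduction to tensor powers.} Kan extension is exact and preserves connectivity, so we may filter $F|_{\Man_3}$ by its homology $E=H_iF$, $i\ge e$. On $\mathcal F$ this is a finite sum of homogeneous functors $E_l$, and $E_l$ is a retract of a sum of copies of $A\mapsto A_\Q^{\otimes l}$. A general morphism $(f,\phi)$ factors as the map $A\to A'\oplus\pi_3SO$ in $\mathcal F$, followed by a retraction to $A'$ that is natural on $\mathcal F$. So it maps $E_l$ into $E_{\le l}$, and acts on $E_{\le l}/E_{<l}$ as $(f,0)$ does. Hence $E$ is a finite extension of retracts of sums of the $\bar C^{\otimes l}|_{\Man_3}$. Their Kan extensions are the $\bar C^{\otimes l}$, by Step 2, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{comparison}}
We treat $\cM\to\cN$. The proof for $\cL\to\cS$ is the same, in dimension $2n\ge8$.

For a functor $F$ on $\Man$, the inclusions $W\subset W\natural W'$ make $C_*(\cM;F)$ a right $C_*(\cM)$-module. Put
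\[\delta(F)=\mathrm{cofib}\big(C_*(\cM;F)\otimes_{C_*\cM}\Q\longrightarrow C_*(\cN;F)\otimes_{C_*\cN}\Q\big).\]
This preserves colimits and connectivity, and $\delta(\Q)=0$. The coefficients $F=\bar C^{\otimes l}$ are also defined on block bundles, and for these we put
\[\wt\delta(F)=\mathrm{cofib}\big(C_*(\wt\cM;F)\otimes_{C_*\cM}\Q\longrightarrow C_*(\wt\cN;F)\otimes_{C_*\cN}\Q\big).\]
These tensor products do not change on inverting $\pi_0$ of the monoids. Representing the basis of Corollary \ref{free} by cycles therefore gives
\begin{equation}\label{product}
\wt\delta(\bar C^{\otimes l})\simeq P_l\otimes\wt\delta(\Q)
\end{equation}
for a non-negatively graded vector space $P_l$.

Resolve $\wt\cM$ by the \v Cech nerve of $\cM\to\wt\cM$, on which $\cM$ acts diagonally, and do likewise for $\wt\cN$. The $j$-simplices fibre over their zeroth vertex with fibre $\Phi^j$. The degeneracies insert the basepoint or repeat an entry, so they are natural on $\Man$. Let $N_j$ be the quotient of $C_*(\Phi^j)$ by the degenerate part. It is admissible by Lemma \ref{phi}, and $1$-connective for $j\ge1$ because $\Phi$ is connected. The skeletal filtration of $\wt\delta(F)$ begins with $\delta(F)$, and its further quotients are $s^j\delta(F\otimes N_j)$ for $j\ge1$.

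Suppose that $\delta(\bar C^{\otimes l})$ is $c$-connective for all $l$, as it is for $c=0$. By Proposition \ref{calculus} the cofibre of $\delta(\bar C^{\otimes l})\to\wt\delta(\bar C^{\otimes l})$ is then $(c+2)$-connective. Taking $l=0$ shows that $\wt\delta(\Q)$ is $(c+2)$-connective, and by (\ref{product}) so is every $\wt\delta(\bar C^{\otimes l})$. Hence every $\delta(\bar C^{\otimes l})$ is $(c+1)$-connective.

By induction $\wt\delta(\Q)=0$. That is, $\wt\cM^+\sslash\cM^+\to\wt\cN^+\sslash\cN^+$ is a homology isomorphism. These spaces are nilpotent, so it is a rational equivalence, which is the theorem.\qed

\section{Stabilization in the Middle Dimension}\label{middle}

\subsection{Moduli of tangential types}
For even $d$ put $W=W_{g,0}$. For a space $B$ over $BO(d)$ let $\mathsf M(B)$ be its Madsen--Tillmann spectrum. For odd $d$ put $W=W_{g,h}$. For $B$ receiving a compatible map from $BO(2n)\langle m'\rangle$, let $\mathsf M(B)$ then be the cofibre of the map from $\Sigma^{-1}\MT\theta^{m'}_{2n}$ to its Madsen--Tillmann spectrum.

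Let $W\to B_W\xrightarrow{u}BO(d)\langle m\rangle$ be the Moore--Postnikov $k$-stage. Thus $B_W\simeq P_{k-1}W\times BO(d)\langle\max(m,k)\rangle$, where $P_{k-1}$ is Postnikov truncation. We quote the following from \cite[Section 9]{GRW17} for even $d$, and for odd $d$ from \cite[Theorems A and B]{LF} in the version with tangential structures proved there.

\begin{theorem}\label{quoted}
The Pontryagin--Thom map from $\colim_h\cM(W_{g,h})$, respectively $\colim_j\cT_{g,h,j}$, to $\Omega^\infty\mathsf M(B_W)\sslash\hAut_*(u)$ is acyclic onto the component $\mathcal G(W)$ that it hits.
\end{theorem}

Let $E=\wt H_{<k}(W)$. It is $H_p$ for even $d$ and $H_p\oplus H_n$ for odd $d$. Let $\Gamma\subset GL(E)$ be the image of $\pi_1\mathcal G(W)$. All rational characteristic numbers of $W$ involving classes of $E^*$ vanish. So its class in $\pi_0\mathsf M(B_W)$ has a finite orbit, and $\Gamma$ is arithmetic.

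\begin{lemma}\label{types}
Under the hypotheses of Theorem \ref{reference}, the map $\mathcal G(W)\to\Omega^\infty_0\mathsf M(BO(d)\langle m\rangle)\times B\Gamma$ is stably surjective in cohomology. Its kernel is generated by the $\kappa_c$ with $c$ of the second kind.
\end{lemma}

\begin{proof}
Let $m\ge k$. The fibre of the map is virtually nilpotent. Its rational homotopy groups come from $\wt H_*(P_{k-1}W)\otimes H_*(BO(d)\langle m\rangle)$, and from the non-negative part of $\Hom(E,\piq_{<k}W)$ with the Lie algebra of $GL(E)$ omitted. Give $H_p\subset E$ weight $2$ and $H_n\subset E$ weight $3$. Then all these are algebraic representations of positive weight, and so is the reduced homology of the fibre. By Borel's vanishing theorem \cite{B81} the map is stably a homology isomorphism.

Let $m=p$ and $q<2p$, and put $\pi=\bigoplus_{p<i\le k}\piq_iBO$. Since $k\le2p-2$, the space $P_{k-1}W$ is rationally the Eilenberg--Mac Lane space of $E$, and its pointed maps to itself and to that of $\pi$ are linear. Rationally, over $B\Gamma$, the space $\mathcal G(W)$ therefore classifies a complex $E$, a map $f\colon E\to\pi$, and a cycle $x$ in
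\[C_*\mathsf M(BO(d)\langle k\rangle)\ \oplus\ s^{-d}\Sym^{>0}(E)\otimes H_*(BO(d)\langle k\rangle).\]
Our component is the one where $f$ and the second coordinate of $x$ vanish. The map of the lemma sends $(E,f,x)$ to $f_*x$.

As in Section \ref{block}, the stable cohomology is free on the Borel classes and the cohomology of connected graphs. There are three sorts of vertices: those given by $x$, with legs in $E$; hairs given by $f$; and, for odd $d$, bivalent vertices $\Hom(H_p,H_n)$. The first summand for $x$ gives isolated vertices, and hence its own $\kappa$-classes. Every other core is a star, indexed by a monomial $p_{i_1}\cdots p_{i_t}c$ with $t\ge1$, $p<4i_s\le k$ and $c\in H^*(BO(d)\langle k\rangle)$. Its $s$-th edge has label $a_s=p$, unless $d$ is odd and $4i_s=n+1$, in which case it contributes the interval on $\{p,n\}$. A cell is present if its labels at the centre satisfy $\sum a_s+|c|>d$. The class $\kappa_{p_{i_1}\cdots p_{i_t}c}$ is represented by the sum of the duals of the $0$-cells present.

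Since $3p>d$ and $2p+k>d$, the whole cube is present if $t\ge3$, if $t=2$ and $c\neq1$, or if $t=1$ and $|c|>q$. The remaining monomials of degree above $d$ are the small ones. For these a single $0$-cell is present if $t=1$ and $4i_1=n+1$, and nothing otherwise. So exactly the monomials of the second kind are lost.
\end{proof}

For even $d$ this proves Theorem \ref{reference}.

\subsection{Proof of Theorem \ref{reference} for odd $d$}
After stabilizing $g$ and $h$, the fibre of $\cT\to\cL$ over $\cL_j$ is $\colim\cM(W_{g,h}\natural V_j)$. By Proposition \ref{handles} below, $\colim\cM(W_{g,h})$ maps to it by a homology isomorphism. Hence $C_*(\cT)\otimes_{C_*\cN}\Q\simeq C_*(\cL)$, and
\begin{equation}\label{lagseq}
\cN^+\longrightarrow\cT^+\longrightarrow\cL^+
\end{equation}
is rationally a fibre sequence.

Over $\cT$ the modules $A=H_p$, $A'=H_n(-,\partial)$ and $L$ have Borel classes $b(A)$, $b(A')$ and $b(L)$. The homology of the fibre is $A$ in degree $p$, an extension of $A'$ by $L^*$ in degree $n$, and $A'^*$ and $A^*$ in degrees $n+1$ and $q$. Dualizing negates Borel classes. By the Dwyer--Weiss--Williams theorem \cite{DWW}, the alternating sum of the Borel classes of the fibre homology of a smooth bundle of compact manifolds is zero. As $d$ is odd this gives
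\[b(L)=\pm2b(A)\pm2b(A').\]
So in Lemma \ref{types} we may replace the map $\cT^+\to K\times K$ given by $(A,A')$ with that given by $(L,A')$.

By the definition of $\mathsf M$, the sequence (\ref{lagseq}) now maps to the fibre sequence
\[Y'\longrightarrow\Omega^\infty_0\mathsf M(BO(d)\langle m\rangle)\times K\times K\longrightarrow\Omega^\infty_0\MT\theta^{m'}_{2n}\times K\]
of rationalized spaces. The relative groups in the middle are $Q_*$, by Lemma \ref{types}. On the right, $\cS^+\simeq\Omega_0^\infty\MT\theta^{m'}_{2n}$ by \cite{GRW17}. By Theorems \ref{blockthm} (iv) and \ref{comparison}, $\cL^+$ is rationally the pullback of $\cS^+\to GW\leftarrow K$. So the relative groups on the right are $\piq_*GW$. Since $\piq_{j+1}GW\cong\Lambda_j$, the long exact sequence of relative groups gives the claim.\qed

\section{Contractibility of the Space of Discs}\label{discs}
It remains to prove the following. Let $d=2n+1\ge7$ and $U_h=U^{n,n+1}_{h,1}$. For a compact connected $\theta^m$-manifold $M$ with non-empty connected boundary put $\bX(M)=\colim_h\cM(M\natural U_h)$. Throughout, $\{a,b\}=\{n,n+1\}$ and $T_a=S^a\times D^b\subset\R^d$.

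\subsection{A semi-simplicial resolution}
\begin{proposition}\label{handles}
The map $\bX(M)\to\bX(M\natural T_a)$ is a homology isomorphism.
\end{proposition}

Call a framed embedded sphere \emph{flat} if the tangential structure on its tubular neighbourhood extends over $\R^d$. Put $N=M\natural T_a\natural U_h$, and fix an open arc in $S^a$ away from the connected sum.

\begin{defn}
A \emph{disc} in $N$ is a neat embedding of $D^b$ with boundary $\{t\}\times S^{b-1}\subset\partial T_a$, for $t$ in the arc. It comes with a normal framing, and a homotopy from the tangential structure on the resulting handle to the standard one, both standard along the boundary. Let $\mathbf K_j(N)$ be the space of disjoint discs $D_0,\dots,D_j$ with $t_0<\dots<t_j$ that admit \emph{duals}: disjoint flat $a$-spheres $S_i$ meeting $D_i$ transversally in one point and missing the other discs.
\end{defn}

\begin{lemma}\label{contractible}
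The space $\colim_h|\mathbf K_\bullet(M\natural T_a\natural U_h)|$ is weakly contractible.
\end{lemma}

\begin{proof}
Being a simplex is an open condition. By the microfibration argument in the proof of \cite[Theorem 5.6]{GRW18}, it suffices to show the following for $h=\infty$: for every simplex $\sigma$, possibly empty, the discrete complex of simplices that can be appended to $\sigma$ is contractible. Let $J$ be a finite subcomplex. Choose a disc $D$ disjoint from $\sigma$ and following it, for instance a parallel copy of its last vertex.

Call a summand $U_1$ \emph{fresh} if it misses all discs and duals chosen so far. Suppose a disc is disjoint from a simplex $\tau$, and tube it to the $b$-sphere of a fresh summand. The $a$-sphere $S$ of that summand is a dual of the new disc. Intersections of the new disc with the duals of $\tau$ can be removed by tubing these to parallel copies of $S$. So the new disc spans a simplex with $\tau$.

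Replace the vertices of $J$, one at a time, by close parallel copies in general position, tubed to fresh spheres. By the previous paragraph this changes the inclusion of $J$ by a homotopy. Call the new vertices $D_i$ and their fresh duals $S_i$. It suffices to modify $D$, away from $\sigma$, so that it misses all the $D_i$, for then tubing it to a fresh sphere gives a cone point. For $b=n$ general position does this.

For $b=n+1$ we use a family version of the Norman trick. There are no triple intersections, so $D$ and the other discs meet $D_i$ in disjoint closed $1$-manifolds $Z$ and $Z'$. As $b\ge4$ these form an unlink. Hence there is an embedded $Z\times[0,1]\subset D_i\setminus Z'$ from $Z$ to a copy $Z_1$ in a small ball $\Delta$ around $D_i\cap S_i$. Use compatible tubular neighbourhoods $D^n\times D_i$ of $D_i$ and $S^n\times\Delta$ of $S_i$, and replace $D^n\times Z\subset D$ by
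\[(S^{n-1}\times Z\times[0,1])\ \cup\ ((S^n\setminus\mathrm{Int}\,D^n)\times Z_1).\]
The result $D'$ is an embedded disc that misses $D_i$ and has no new intersections.

To give $D'$ its structure, embed $S^n\times\Delta=T_n$ in $\R^{n+1}\times\R^n$. Arrange that $Z_1$ lies at constant radius and that $Z\times[0,1]$ arrives radially from outside. Let $D''$ be the disc obtained by dragging $D$ along $Z\times[0,1]$. Then $D'$ and $D''$ agree outside $T_n$, and their parts in $T_n$ are isotopic in $\R^d$ across $D^{n+1}\times Z_1$. Since $S_i$ is flat, the framing and the homotopy transfer from $D''$ to $D'$. Now repeat this for each $i$.
\end{proof}

\subsection{Proof of Proposition \ref{handles}}
Connectivity refers to homology here. We show that if $\bX(M)\to\bX(M\natural T_b)$ is $c$-connected for all $M$, then $\bX(M)\to\bX(M\natural T_a)$ is $(c+1)$-connected for all $M$. Starting from $c=0$ and alternating $a$ and $b$ proves the proposition.

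Let $\bX_j$ be the stabilized moduli space of $N$ together with a point of $\mathbf K_j(N)$. By Lemma \ref{contractible}, $|\bX_\bullet|\simeq\bX(M\natural T_a)$. By isotopy extension, $\bX_j$ is the stabilized moduli space of the complements of the discs. Removing the duals $S_1,\dots,S_j$ as well exhibits such a complement as $M'\natural T_b^{\natural j}$. Here $M'$ has the same boundary as $M$, and $M'\natural U_j\natural T_a\cong N$, with tangential structures because the duals are flat. Enlarging $T_a$ to $U_1$ gives $M'\natural U_{j+1}\cong M\natural U_{h+1}$. So $M'$ is stably unique, and $\bX_j\simeq\bX(M'\natural T_b^{\natural j})$.

Let $\rho\colon\bX(M\natural T_a)\to\bX(M\natural U_1)$ be induced by $T_a\subset U_1$. The composite
\[\bX(M')\longrightarrow\bX_j\longrightarrow\bX(M\natural T_a)\xrightarrow{\ \rho\ }\bX(M\natural U_1)\]
is stabilization by $U_{j+1}$, and so a homology isomorphism. Its first map is $c$-connected by assumption. Hence $\bX_j\to\bX(M\natural U_1)$ is $(c+1)$-connected for $j\ge1$, and a homology isomorphism for $j=0$. On realizing, $\rho$ is $(c+2)$-connected. The composite of $\bX(M)\to\bX(M\natural T_a)$ with $\rho$ is a homology isomorphism, so that map is $(c+1)$-connected.\qed

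\end{document}
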